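\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\rb}{\bar\rho}
\newcommand{\pb}{\bar\pi}
\newcommand{\Xall}{\widehat X}
\allowdisplaybreaks

\title[Asymptotic Threshold for $q$-Colorability]
{The Asymptotic Threshold for \lowercase{$q$}-Colorability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider proper $q$-colorings of the random graph $G(n,d/n)$, where $d$ and $q$
are fixed and $q$ is large. Coja-Oghlan and Vilenchik proved that colorings exist up
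to the condensation point $d=(2q-1)\ln q-2\ln 2+o_q(1)$, and Coja-Oghlan proved that
there are none beyond $(2q-1)\ln q-1+o_q(1)$.

We close the gap between these bounds, showing that the threshold is
$(2q-1)\ln q-1+O(\ln q/q)$, as predicted by the cavity method. In the condensed phase
that lies between the two values we also find, to leading order in $q$, the
exponential growth rate of the number of colorings. All the bounds come from the
first two moments of a count in which a coloring is discounted for each vertex that
could be recolored.
\end{abstract}

\maketitle

\section{Introduction}

A $q$-coloring of a graph gives each vertex one of $q$ colors, so that the two ends
of every edge differ. We write $Z_q(G)$ for the number of $q$-colorings of $G$. The
random graph $G(n,d/n)$ has $n$ vertices and contains each possible edge independently
with probability $d/n$. The problem of finding its chromatic number goes back to
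Erd\H os and R\'enyi~\cite{ER}. It amounts to locating, for each $q\ge3$, the average
degree $d$ at which $q$-colorings cease to exist. Achlioptas and Friedgut~\cite{AF}
showed that the transition is sharp, though their theorem does not say where it is.
Throughout, ``almost surely'' means with probability tending to 1 as $n\to\infty$,
all other parameters being fixed.

For a random constraint satisfaction problem, the first moment of the number of
solutions bounds the threshold from above, and the second moment bounds it from below.
The two bounds rarely agree, because solutions come in clusters, and a few satisfiable
instances with large clusters inflate the moments. In $k$-XORSAT this effect can be
removed completely. One repeatedly deletes variables that appear in at most one
equation, and for the remaining 2-core the two bounds coincide. Dubois and
Mandler~\cite{DM} carried this out for $k=3$, and Pittel and Sorkin~\cite{PS} for all
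$k$ (see also~\cite{DGMMPR}). In coloring no such preprocessing is available, since
the set of vertices that can be recolored varies from one coloring to another.

The first moment shows that $G(n,d/n)$ is almost surely not $q$-colorable if
$d>(2q-1)\ln q$. Achlioptas and Naor~\cite{AN} used the second moment to show that it
is almost surely $q$-colorable if $d<2(q-1)\ln(q-1)$. The best bounds for large $q$
that we know of place the threshold between
\begin{equation}\label{gap}
 (2q-1)\ln q-2\ln2-o_q(1)\qquad\text{and}\qquad(2q-1)\ln q-1+o_q(1).
\end{equation}
The lower bound is due to Coja-Oghlan and Vilenchik~\cite{CV}, and the upper bound to
Coja-Oghlan~\cite{C13}. The lower bound marks a real obstacle. Bapst, Coja-Oghlan,
Hetterich, Ra\ss mann and Vilenchik~\cite{BCHRV} proved that it is the location of the
\emph{condensation} transition. Beyond it, $Z_q$ is typically exponentially smaller
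than its mean, so that a second-moment argument for $Z_q$ cannot succeed. On the basis
of the non-rigorous cavity method, Krz\k aka\l a, Pagnani and Weigt~\cite{KPW}
predicted that colorings nonetheless survive up to the right end of \eqref{gap}.

Our main result confirms this prediction.

\begin{theorem}\label{main}
There are absolute constants $C$ and $q_0$ such that the following holds for all
$q\ge q_0$. If
\[
 d<(2q-1)\ln q-1-C\,\frac{\ln q}{q}
\]
then $G(n,d/n)$ is almost surely $q$-colorable, while if
\[
 d>(2q-1)\ln q-1+C\,\frac{\ln q}{q}
\]
then it is almost surely not $q$-colorable.
\end{theorem}

Thus the chromatic number of $G(n,d/n)$ is determined for every large $d$ outside a
sequence of intervals whose lengths tend to 0. The theorem locates the threshold up to
a vanishing error. It does not give its exact value for a fixed $q$.

It also follows that there is a colorable phase beyond condensation, and we can count
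the colorings there. Let
\begin{equation}\label{Lambda}
 \Lambda(\theta)=1-\theta+\theta\ln(2\theta).
\end{equation}
Since $\Lambda'(\theta)=\ln(2\theta)$, this function increases from $1/2$ to $\ln2$ as
$\theta$ goes from $1/2$ to $1$.

\begin{theorem}\label{count}
Fix $\gamma\in(1,2\ln2)$, and let $\theta_\gamma\in(1/2,1)$ be the root of
$\Lambda(\theta)=\gamma/2$. There is a constant $C_\gamma$ such that for all
sufficiently large $q$, with $d=(2q-1)\ln q-\gamma$, almost surely
\[
 \left|\frac1n\ln Z_q\bigl(G(n,d/n)\bigr)-\frac{\theta_\gamma\ln2}{q}\right|
 \le C_\gamma\frac{\ln q}{q^2}.
\]
\end{theorem}

The value $\theta_\gamma\ln2/q$ is the one-step replica symmetry breaking prediction
of Zdeborov\'a and Krz\k aka\l a~\cite{ZK}. It is strictly smaller than the
first-moment value $\gamma/(2q)$.

Where the XORSAT argument deletes flexible variables, ours discounts them. A coloring
receives a factor $1/2$ for each vertex that can be recolored on its own, so that a
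cluster has total weight close to 1. We then divide by the average weight of a vertex
of the same degree. After this normalization, symmetry among the colors makes the
weights of two unrelated colorings uncorrelated to first order, which is what the
second moment needs. The same weighted count gives the upper bound.

\subsection*{Other related work}
Weighted second moments were introduced for $k$-SAT by Achlioptas and Peres~\cite{AP}.
Discounting solutions that admit single-variable changes is a standard way to improve
first moments; see Kirousis, Kranakis, Krizanc and Stamatiou~\cite{KKKS}. The
inequality behind our upper bounds is a form of the satisfiability coding lemma of
Paturi, Pudl\'ak and Zane~\cite{PPZ}. Coja-Oghlan and Panagiotou passed the condensation
point by moment methods inspired by the cavity method, for $k$-NAESAT~\cite{CP12} and
for $k$-SAT~\cite{CP16}; Theorem~\ref{main} is the coloring analog of their results.
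For large $k$, Ding, Sly and Sun~\cite{DSS} then found the exact $k$-SAT threshold, and
Sly, Sun and Zhang~\cite{SSZ} counted the solutions of regular NAESAT in its condensed
phase. For coloring, Ayre, Coja-Oghlan and Greenhill~\cite{ACG} proved upper bounds on
the threshold by interpolation. Recently, Carenini~\cite{Car} (see also~\cite{OAI})
proved that the $k$-SAT threshold converges for every $k\ge3$, and Zakharov~\cite{Zak}
did the same for $k$-NAESAT and hypergraph 2-coloring.

The unweighted part of our second moment is the function studied in~\cite{AN}, and we
follow~\cite{CV} in classifying overlap matrices by their large entries. Our passage to
independent Poisson variables is analogous to the allocation scheme in~\cite{PS}.

\subsection*{Outline}
Section~\ref{background} defines the weights and records their basic properties.
Section~\ref{spaces} replaces $G(n,d/n)$ by a multigraph in which the neighborhoods of
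the vertices are nearly independent. Section~\ref{moments} computes the first moment,
reduces the second to bounds on a function $F$, and deduces Theorem~\ref{main}.
Section~\ref{analysis} proves the bounds on $F$. Section~\ref{counting} proves
Theorem~\ref{count}.

\section{Proof background}\label{background}

From now on $q$ exceeds a suitable absolute constant, and
\[
 \ell=\ln q,\qquad r=q-1,\qquad d=(2q-1)\ell-\gamma,\qquad
 0\le\gamma\le3,\qquad \tfrac12\le\theta\le1 .
\]
The constants implied by $O$, $\Omega$ and $\Theta$ are absolute, and $o_q(1)$ denotes a
term that tends to 0 as $q\to\infty$, uniformly in everything else. A star, as in
$O_*$, allows the constant to depend on $q$, $d$ and $\theta$, but not on $n$. We write
$H$ for entropy and $\KL$ for relative entropy, both with natural logarithms. The
first-moment exponent is
\begin{equation}\label{s}
 s:=\ell+\frac d2\ln\Bigl(1-\frac1q\Bigr)=\frac{\gamma}{2q}+O(\ell/q^2).
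\end{equation}

\begin{definition}
A degree $D$ is \emph{typical} if $|D-d|\le q$. In a coloring $\sigma$, a color is
\emph{absent} at a vertex if it is used neither there nor on any neighbor. A vertex is
\emph{free} if its degree is typical and some color is absent at it. We write
$\Phi(\sigma)$ for the number of free vertices.
\end{definition}

\begin{remark}\label{coding}
If a multigraph $G$ is $q$-colorable then, summing over its colorings,
\[
 \sum_\sigma\theta^{\Phi(\sigma)}\ge Z_q(G)^{\log_2(2\theta)} .
\]
In particular, for $\theta=1/2$ the sum is at least $1$.
\end{remark}

\begin{proof}
Let $\sigma$ be a uniformly random coloring. Given the colors of all other vertices, a
free vertex $v$ has at least two equally likely colors. Hence
\[
 \ex[\Phi]\ln2\le\sum_vH\bigl(\sigma_v\mid\sigma_{v'},\,v'\ne v\bigr)
 \le\sum_vH\bigl(\sigma_v\mid\sigma_{v'},\,v'<v\bigr)=\ln Z_q .
\]
By Jensen's inequality the sum is at least
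$Z_q\,\theta^{\ex[\Phi]}\ge Z_q^{1+\log_2\theta}$.
\end{proof}

Consider a vertex of degree $D$ whose neighbors are colored independently and uniformly
with the $r$ colors other than its own. Let $p_D$ be the probability that it is free;
thus $p_D=0$ unless $D$ is typical. Put $\omega_D=1-(1-\theta)p_D$. We define the
\emph{weight} of a vertex of degree $D$ by
\[
 w=\begin{cases}\theta/\omega_D&\text{if the vertex is free,}\\
 1/\omega_D&\text{otherwise.}\end{cases}
\]
In the experiment just described, $w$ has mean 1. Let $V_D$ be its variance. The weight
of a coloring is the product of the weights of the vertices,
\begin{equation}\label{W}
 W_\theta(\sigma)=\theta^{\Phi(\sigma)}/\Pi_\theta,\qquad
 \Pi_\theta:=\prod_v\omega_{\deg v}.
\end{equation}

\begin{lemma}\label{weights}
\textup{(a)} For all $D$ we have $p_D=O(1/q)$ and $V_D=O(1/q)$, and
$1/2\le w\le1+O(1/q)$.

\textup{(b)} If $D$ is Poisson with mean $d+O(\ell)$, then the probability that $D$ is
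not typical is $\exp(-\Omega(q/\ell))$, and, each with error $O(\ell/q^2)$,
\[
 \ex[p_D]=\frac1q,\qquad \ex[-\ln\omega_D]=\frac{1-\theta}q,\qquad
 \ex[V_D]=\frac{(1-\theta)^2}q .
\]

\textup{(c)} If the colors of the $D$ neighbors are drawn independently from any
distribution $\alpha$ on the $r$ colors, then $\ex[w]\le1$ and $\ex[w^2]\le1+V_D$.
\end{lemma}

\begin{proof}
The expected number of absent colors is $\mu_D=r(1-1/r)^D$. For typical $D$ it is
$O(1/q)$, and the Bonferroni inequalities give $\mu_D-\mu_D^2/2\le p_D\le\mu_D$. So for
such $D$, each of $p_D$, $-\ln\omega_D$ and $V_D=(1-\theta)^2p_D(1-p_D)/\omega_D^2$ is
within $O(q^{-2})$ of $\mu_D$, $(1-\theta)\mu_D$ and $(1-\theta)^2\mu_D$ respectively.
For other $D$ all three vanish. This gives (a).

If $D$ is Poisson with mean $\la=d+O(\ell)$, then $\la/r=2\ell+O(\ell/q)$, and so
$\ex[\mu_D]=re^{-\la/r}=1/q+O(\ell/q^2)$. Chernoff's bound gives the stated probability
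of an atypical degree. Since $\mu_D\le q$, such degrees contribute negligibly to
$\ex[\mu_D]$, and (b) follows.

For (c), it is enough to show that the uniform distribution maximizes the probability
that all $r$ colors appear. Among the maximizers choose $\alpha$ with $\sum\alpha_i^2$
least, and suppose that $\alpha_1\ne\alpha_2$. Condition on which samples fall in
$\{1,2\}$ and on the values of the others. If $j\ge1$ samples fall there, both colors
appear with probability $1-p^j-(1-p)^j$, where $p=\alpha_1/(\alpha_1+\alpha_2)$. This is
largest at $p=1/2$. So averaging $\alpha_1$ and $\alpha_2$ gives a maximizer with a
smaller sum of squares, a contradiction.
\end{proof}

\section{Probability spaces}\label{spaces}

We work with the multigraph $M$ on $n$ vertices whose $m=dn/2$ edges are independent,
uniformly random ordered pairs of vertices. A multigraph with a loop has no colorings.
When discussing $M$ we take $d$ rational, and let $n$ run through the multiples of a
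fixed integer, chosen so that $m$ and $n/q$ are integers.

We use two published sharp threshold results. Fix $q\ge3$. Achlioptas and
Friedgut~\cite{AF} proved that there is a sequence $d(n)$ such that, for every $\e>0$,
the graph $G(n,(1-\e)d(n)/n)$ is almost surely $q$-colorable and
$G(n,(1+\e)d(n)/n)$ is almost surely not. Achlioptas and Coja-Oghlan~\cite{AC} (see
also~\cite{BCHRV}) proved the same statement for the property $Z_q\ge e^{yn}$, for
each fixed $y\in(0,\ell)$. The second result is needed only for the lower bound in
Theorem~\ref{count}.

\begin{lemma}\label{transfer}
\textup{(a)} If $M$ is almost surely not $q$-colorable, then the same is true of
$G(n,d'/n)$ for every $d'>d$.

\textup{(b)} If $M$ is $q$-colorable with probability $\Omega_*(1)$, then $G(n,d'/n)$
is almost surely $q$-colorable for every $d'<d$.

The same holds for the property $Z_q\ge e^{yn}$, where $0<y<\ell$, if in the conclusion
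$y$ is replaced by any larger number in \textup{(a)}, and by any smaller positive number
in \textup{(b)}.
\end{lemma}

\begin{proof}
The multigraph $M$ is simple with probability $\Omega_*(1)$, and is then a uniformly
random graph with $m$ edges. For $d'>d$, $G(n,d'/n)$ almost surely has more than $m$
edges. As the properties are monotone, this gives (a).

Deleting loops and repeated edges from $M$ leaves a graph that is uniform given its
number of edges, and that number is almost surely at least $m-\sqrt n$. So in (b) the
property holds with probability $\Omega_*(1)$ for $G(n,d''/n)$, where $d'<d''<d$. Hence
$\liminf d(n)\ge d''$, and the sharp threshold gives the claim.

In both arguments we pass to arbitrary $n$ by taking induced subgraphs. Deleting
$j=O_*(1)$ vertices preserves colorability, and leaves at least $q^{-j}$ times as many
colorings.
\end{proof}

Next we describe $M$ from the viewpoint of a fixed partition of the vertices into
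classes, indexed by $u$ and of sizes $n_u$. A half-edge has \emph{type} $(u,u')$ if it
lies in class $u$ and its partner lies in class $u'$. Let $N_{uu'}=N_{u'u}$ be the number
of half-edges of this type, and write $N_u=(N_{uu'})_{u'}$. We will be given a symmetric
relation of \emph{compatibility} between distinct classes, and will consider only arrays
$N$ supported on compatible pairs. The \emph{profile} $\xi_v$ of a vertex $v$ lists, for
each class $u'$ compatible with that of $v$, the number of edges from $v$ to class $u'$.

Given $N$, the half-edges choose their vertices independently and uniformly within their
classes. Given the profiles as well, the half-edges of type $(u,u')$ are paired uniformly
at random with those of type $(u',u)$.

\begin{lemma}\label{poisson}
Let $g$ be a function of profiles that lies between two positive constants. For each
nonempty class $u$, let $\pr_u$ be the law of a vector of independent Poisson variables
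with means $\la_{uu'}$, where $\la_{uu'}>0$ whenever $N_{uu'}>0$. Let $\pr_u^g$ have
density $g/\ex_u[g]$ with respect to $\pr_u$, and let $S_u$ denote a sum of $n_u$
independent samples from either law. Then
\begin{equation}\label{alloc}
 \ex\Bigl[\prod_vg(\xi_v)\Bigm|N\Bigr]
 =\prod_u\ex_u[g]^{n_u}\cdot\prod_u\frac{\pr_u^g(S_u=N_u)}{\pr_u(S_u=N_u)} .
\end{equation}
If $\la_{uu'}=N_{uu'}/n_u$, the last product is at most $n^{O_*(1)}$. It is $O_*(1)$ if,
in addition, all $n_u$ and all compatible $N_{uu'}$ are $\Omega_*(n)$.
\end{lemma}

\begin{proof}
Independent Poisson variables with a common mean, conditioned on their sum, are
distributed as a uniform allocation. This gives \eqref{alloc}. Suppose that
$\la_{uu'}=N_{uu'}/n_u$, and let $j$ be the number of classes compatible with $u$. A
Poisson variable with integer mean $N\ge1$ equals $N$ with probability at least
$1/(e\sqrt N)$. So the denominator for $u$ is $\Omega_*(n^{-j/2})$, which proves the
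first bound.

Under the additional hypothesis, $\pr_u^g$ gives mass $\Omega_*(1)$ to each point of
$\{0,1\}^j$. It is therefore a mixture in which the uniform law on $\{0,1\}^j$ has weight
$\Omega_*(1)$. Except with exponentially small probability, $\Omega_*(n)$ of the summands
of $S_u$ come from this component, and their sum has no atom larger than $O_*(n^{-j/2})$.
So the numerator is $O_*(n^{-j/2})$.
\end{proof}

\section{Counting weighted colorings, and the main result}\label{moments}

Let $\Xall_\theta$ be the sum of $W_\theta(\sigma)$ over all colorings $\sigma$ of $M$.
Let $X_\theta$ be the same sum over the \emph{balanced} colorings, those that use each
color $n/q$ times.

\begin{lemma}\label{first}
We have $\ex[\Xall_\theta]\le n^{O_*(1)}e^{ns}$ and
$\ex[X_\theta]=\Omega_*(n^{-r/2}e^{ns})$.
\end{lemma}

\begin{proof}
Fix a map $\sigma$ from vertices to colors. Apply Lemma~\ref{poisson} to its color
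classes, with distinct colors compatible and with $g=w$. Under $\pr_u$, given the degree,
the colors of the neighbors are independent and identically distributed. So
$\ex_u[w]\le1$ by Lemma~\ref{weights}(c), and $\ex[W_\theta(\sigma)\mid N]\le n^{O_*(1)}$.
The probability that $\sigma$ is a coloring is at most $(1-1/q)^m$. Summing over the
$q^n$ maps proves the first bound.

There are $\Theta_*(n^{-r/2}q^n)$ balanced maps, and each is a coloring with probability
exactly $(1-1/q)^m$. Given that it is, $N$ is multinomial, and with probability at
least $1/2$,
\begin{equation}\label{typN}
 N_{uu'}=\frac nq\cdot\frac dr+O_*(\sqrt n)\qquad\text{for all }u\ne u'.
\end{equation}
Now use \eqref{alloc} with all $\la_{uu'}=d/r$. The weight has mean 1 given the degree.
Hence $\ex_u[w]=1$, and the degree is Poisson with mean $d$ under $\pr_u^w$ as well as
under $\pr_u$. By symmetry, each coordinate has mean $d/r$ under both laws. These laws do
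not depend on $n$, have finite variance, and charge every nonnegative integer vector. By
the local limit theorem, \eqref{typN} implies that every numerator and denominator in
\eqref{alloc} is $\Theta_*(n^{-r/2})$. Thus
\begin{equation}\label{condW}
 \ex[W_\theta(\sigma)\mid N]=\Theta_*(1)\qquad\text{for $N$ satisfying \eqref{typN},}
\end{equation}
and the second bound follows.
\end{proof}

For the second moment, consider two balanced maps $\sigma$ and $\tau$. The classes are
now the pairs $u=(a,b)$ of a $\sigma$-color and a $\tau$-color, and $(a,b)$ is compatible
with $(a',b')$ if $a\ne a'$ and $b\ne b'$. The \emph{overlap} $\rho=(n_u/n)$ is a
$q\times q$ matrix with row and column sums $1/q$. Let $\pi=N/(2m)$. This is a symmetric
probability distribution on the compatible pairs with $\rho_u\rho_{u'}>0$. We compare it
with the distribution on compatible pairs given by
\[
 \pi^\rho_{uu'}=\frac{\rho_u\rho_{u'}}Q,\qquad Q=1-\frac2q+\sum_u\rho_u^2 .
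\]
Write $\rb$ for the constant matrix with entries $q^{-2}$, and $\pb=\pi^{\rb}$.

For a class $u$ with $\rho_u>0$, let $\pr_u$ and $\pr^0_u$ be the Poisson laws on profiles
with respective means
\[
 \la_{uu'}=\frac{d\,\pi_{uu'}}{\rho_u},\qquad
 \la^0_{uu'}=\frac{d\,\pi^\rho_{uu'}}{\rho_u}=\frac{d\,\rho_{u'}}Q .
\]
A profile determines the weights $w$ and $w'$ of the vertex under $\sigma$ and under
$\tau$. Put
\[
 \Psi_u=\ln\ex_u[ww'],\qquad
 K_u=\KL(\pr_u\|\pr_u^0)
 =\sum_{u'}\Bigl(\la_{uu'}\ln\frac{\la_{uu'}}{\la^0_{uu'}}-\la_{uu'}+\la^0_{uu'}\Bigr).
\]
Then $\sum_u\rho_uK_u=d\,\KL(\pi\|\pi^\rho)$. Define
\begin{equation}\label{F}
 F(\rho,\pi)=f(\rho)+\sum_u\rho_u\Bigl(\Psi_u-\frac{K_u}2\Bigr),\qquad
 f(\rho)=H(\rho)+\frac d2\ln Q .
\end{equation}

\begin{lemma}\label{second}
The contribution to $\ex[X_\theta^2]$ from a given $(\rho,\pi)$ is at most
$n^{O_*(1)}e^{nF(\rho,\pi)}$. In a fixed neighborhood of $(\rb,\pb)$ it is
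\[
 O_*\bigl(n^{-(q^2-1)/2-(k-1)/2}\,e^{nF(\rho,\pi)}\bigr),
\]
where $k=q^2r^2/2$ is the number of unordered compatible pairs.
\end{lemma}

\begin{proof}
There are $n!/\prod_un_u!\le e^{nH(\rho)}$ pairs $(\sigma,\tau)$ with overlap $\rho$. For
each of them, the probability of $N$ is
\[
 m!\prod_{\{u,u'\}}\frac{(2\rho_u\rho_{u'})^{N_{uu'}}}{N_{uu'}!}
 \le\exp\bigl(m\ln Q-m\KL(\pi\|\pi^\rho)\bigr).
\]
Near $(\rb,\pb)$, Stirling's formula improves these two bounds by factors
$O_*(n^{-(q^2-1)/2})$ and $O_*(n^{-(k-1)/2})$. Multiply them by the bound of
Lemma~\ref{poisson} for $g=ww'$.
\end{proof}

The matrix $R=q\rho$ is doubly stochastic. Call an entry of $R$ \emph{heavy} if it exceeds
$3/5$. Each row and column has at most one heavy entry. Renaming the colors of $\tau$ does
not affect $F$, so we fix for each $\rho$ a renaming that puts all heavy entries on the
diagonal. We then set
\[
 t_a=1-R_{aa},\qquad T=\sum_at_a .
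\]
We call $\rho$ \emph{central} if there is no heavy entry, \emph{diagonal} if
$T<q^{1/10}$, and \emph{intermediate} otherwise. A diagonal overlap has heavy entries, so
the three cases are disjoint.

\begin{lemma}\label{Flemma}
For all $\rho$ and $\pi$ as above,
\begin{align}
 F&\le2s-\tfrac14\KL(\rho\|\rb)-\tfrac d4\KL(\pi\|\pi^\rho)
   &&\text{if $\rho$ is central,}\label{Fc}\\
 F&\le2s-\frac1{5q}&&\text{if $\rho$ is intermediate,}\label{Fi}\\
 F&\le s+\frac{(1-\theta)^2+\theta^2}q+O(\ell/q^2)&&\text{if $\rho$ is diagonal.}
   \label{Fd}
\end{align}
\end{lemma}

The three bounds are Claims~\ref{central}, \ref{intermediate} and~\ref{diagonal} of the
next section.

\begin{corollary}\label{sum}
Central and intermediate overlaps together contribute $O_*(n^{-r}e^{2ns})$ to
$\ex[X_\theta^2]$. Diagonal overlaps contribute at most
\[
 n^{O_*(1)}\exp\Bigl[n\Bigl(s+\frac{(1-\theta)^2+\theta^2}q+O(\ell/q^2)\Bigr)\Bigr].
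\]
\end{corollary}

\begin{proof}
There are $n^{O_*(1)}$ pairs $(\rho,\pi)$, so the second statement is immediate. The map
$\rho\mapsto\pi^\rho$ is Lipschitz. By Pinsker's inequality, \eqref{Fc} therefore gives
\[
 F\le2s-\Omega_*\bigl(\|\rho-\rb\|^2+\|\pi-\pb\|^2\bigr)
\]
for central $\rho$. With \eqref{Fi}, this shows that the terms outside a small fixed
neighborhood of $(\rb,\pb)$ contribute $e^{2ns-\Omega_*(n)}$. Inside it, $\rho$ has $r^2$
free coordinates and $\pi$ has $k-1$, each on a lattice of spacing $\Theta_*(1/n)$. The
Gaussian sum over these coordinates is $O_*(n^{r^2/2+(k-1)/2})$. Now apply
Lemma~\ref{second}, noting that $(q^2-1-r^2)/2=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\theta=1/2$, and let $C$ be a large absolute constant. By Lemma~\ref{transfer} it
suffices to study $M$ at one rational value of $d$ on each side of the threshold.

First choose $d$ with $1-C\ell/q<\gamma<1-C\ell/(2q)$. The empirical degree distribution
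of $M$ converges in probability to the Poisson law with mean $d$. So by
Lemma~\ref{weights}(b), for any $\theta$, almost surely
\begin{equation}\label{Pi}
 -\frac1n\ln\Pi_\theta=\frac{1-\theta}q+O(\ell/q^2).
\end{equation}
By Lemma~\ref{first} and Markov's inequality, almost surely
$\Xall_\theta\le e^{n(s+q^{-2})}$. With \eqref{s}, this gives
\[
 \Pi_{1/2}\,\Xall_{1/2}\le\exp\Bigl[n\Bigl(\frac{\gamma-1}{2q}+O(\ell/q^2)\Bigr)\Bigr]<1 .
\]
The left side is $\sum_\sigma2^{-\Phi(\sigma)}$. By Remark~\ref{coding}, $M$ is not
$q$-colorable.

Next choose $d$ with $1+C\ell/(2q)<\gamma<1+C\ell/q$. Then by \eqref{s}, $s$ exceeds
$1/(2q)$ by more than the error term in Corollary~\ref{sum}. So the diagonal overlaps
contribute $e^{2ns-\Omega_*(n)}$, and $\ex[X_{1/2}^2]=O_*(n^{-r}e^{2ns})$. By the
Cauchy--Schwarz inequality and Lemma~\ref{first},
\[
 \pr(M\text{ is $q$-colorable})\ge\frac{\ex[X_{1/2}]^2}{\ex[X_{1/2}^2]}=\Omega_*(1).
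 \qedhere
\]
\end{proof}

\section{Analysis of the function $F$ to prove Lemma~\ref{Flemma}}\label{analysis}

The weights can add at most about $1/(4q)$ to $f$ (Claim~\ref{vertex}). For intermediate
overlaps this is harmless, because $f$ is already about $1/(2q)$ below its central value
$f(\rb)=2s$. For central overlaps we need the gain to vanish quadratically at $\rb$
(Claims~\ref{corr} and~\ref{quad}). For diagonal overlaps the weights help: a vertex on
which $\sigma$ and $\tau$ disagree is usually free in both, and so pays a factor
$\theta^2$.

Since $\rho_u\le1/q$ for every $u$, the mean degree under $\pr_u^0$ is
\begin{equation}\label{meandeg}
 \sum_{u'}\la^0_{uu'}=\frac{d\,Q_u}Q=d+O(\ell),\qquad Q_u:=1-\frac2q+\rho_u .
\end{equation}
We will use the variational inequality for relative entropy: for any bounded function $h$
of the profile,
\begin{equation}\label{DV}
 \ex_u[h]\le K_u+\ln\ex_u^0[e^h].
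\end{equation}

\begin{claim}\label{vertex}
For every class $u=(a,b)$ with $\rho_u>0$, we have $\Psi_u\le O(1/q)$ and
\begin{equation}\label{univ}
 \Psi_u-\frac{K_u}2\le\frac{(1-\theta)^2}q+O(\ell/q^2).
\end{equation}
If $a\ne b$, then also
\begin{equation}\label{off}
 \Psi_u-\frac{K_u}2\le2\ln\theta+O\bigl(1/q+\ell(t_a+t_b)\bigr).
\end{equation}
\end{claim}

\begin{proof}
Given the degree $D$, the Cauchy--Schwarz inequality and Lemma~\ref{weights}(c) give
\begin{equation}\label{CS}
 \ex_u[ww'\mid D]\le1+V_D .
\end{equation}
So $\Psi_u\le\ex_u[V_D]=O(1/q)$. By \eqref{DV} with $h=2V_D$,
\[
 \ex_u[V_D]\le K_u/2+\ex^0_u[V_D]+O(q^{-2}).
\]
Now \eqref{meandeg} and Lemma~\ref{weights}(b) give \eqref{univ}.

Suppose $a\ne b$. Let $\mathcal E$ be the event that the degree is not typical, or that
some neighbor has $\sigma$-color $b$ or $\tau$-color $a$. Outside $\mathcal E$ the vertex
is free in both colorings. As $\theta^{-2}\le4$,
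\[
 \ex_u[ww']\le\theta^2\bigl(1+3\,\pr_u(\mathcal E)\bigr)\bigl(1+O(1/q)\bigr).
\]
By \eqref{DV} with $h$ equal to 6 times the indicator of $\mathcal E$, we have
$3\,\pr_u(\mathcal E)\le K_u/2+O(\pr^0_u(\mathcal E))$. A compatible class with
$\sigma$-color $b$ has $\tau$-color different from $b$, so these classes have total
$\rho$-mass at most $t_b/q$. Likewise, the compatible classes with $\tau$-color $a$ have
mass at most $t_a/q$. Therefore
\[
 \pr_u^0(\mathcal E)\le O(1/q)+\frac{d\,(t_a+t_b)}{qQ},
\]
and \eqref{off} follows.
\end{proof}

The classes compatible with a given one form an $r\times r$ array. For a probability
distribution $\nu$ on such an array, with marginals $\alpha$ and $\alpha'$, put
\[
 A(\nu)=r^2\sum_{i,j}\Bigl(\nu_{ij}-\frac1{r^2}\Bigr)^2,\qquad
 B(\nu)=r\sum_i\Bigl(\alpha_i-\frac1r\Bigr)^2+r\sum_j\Bigl(\alpha'_j-\frac1r\Bigr)^2 .
\]

\begin{claim}\label{corr}
If the classes of the $D$ neighbors of a vertex are drawn independently from $\nu$, then
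\[
 \ex[ww']\le1+O(1/q)\bigl(A(\nu)+d\,B(\nu)\bigr).
\]
\end{claim}

\begin{proof}
Let $\delta^2=A(\nu)+dB(\nu)$. If $D$ is not typical, or if $\delta=0$, the left side
is 1. If $\delta\ge1/4$, the claim follows from \eqref{CS}. So assume that $D$ is typical
and $0<\delta<1/4$.

Let $L$ be the space of complex functions on $r$ points, with the $L^2$ norm of the
uniform measure. Regard $h=w-1$ as a function of the $D$ neighboring colors. It is then an
element of $L^{\otimes D}$ with $\|h\|^2=V_D$. Define bilinear forms on $L$ by
\[
 P(x,y)=\frac1{r^2}\sum_{i,j}x_iy_j,\qquad
 E(x,y)=\sum_{i,j}\Bigl(\nu_{ij}-\frac1{r^2}\Bigr)x_iy_j,
\]
and consider the polynomial $p(z)=(P+zE)^{\otimes D}(h,h)$. By Lemma~\ref{weights}(c),
\[
 \ex[ww']=1+\ex[w-1]+\ex[w'-1]+p(1)\le1+p(1).
\]
By the symmetry among the colors, $h$ has conditional mean 0 given any one coordinate,
under the uniform measure. Hence $p(0)=p'(0)=0$.

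Split $L$ into the constants and the functions of mean 0. We have $E(1,1)=0$. By the
Cauchy--Schwarz inequality, $E$ has norm at most $\sqrt{A(\nu)}$, and the functionals
$E(1,\cdot)$ and $E(\cdot,1)$ have norm at most $\sqrt{B(\nu)}$. So for $|z|=1/(4\delta)$,
the norm of $P+zE$ is at most that of the matrix
\[
 \begin{pmatrix}1&\e\\ \e&1/4\end{pmatrix},\qquad \e=\frac1{4\sqrt d},
\]
which is at most $1+4\e^2/3=1+1/(12d)$. Since $D\le2d$, it follows that $|p(z)|\le2V_D$
on this circle. The circle has radius greater than 1, and the maximum principle applied to
$p(z)/z^2$ gives $|p(1)|\le32\,\delta^2V_D$.
\end{proof}

We measure the distance from $\rho$ to $\rb$ by
\[
 \chi^2:=\sum_{a,b}\Bigl(R_{ab}-\frac1q\Bigr)^2=q^2\sum_u(\rho_u-q^{-2})^2 .
\]

\begin{claim}\label{quad}
For all $\rho$ and $\pi$, we have $\sum_u\rho_u(\Psi_u-K_u/4)\le O(\chi^2/q)$.
\end{claim}

\begin{proof}
Fix $u=(a,b)$ with $\rho_u>0$. Write $\la$ and $\la^0$ for the mean degrees under $\pr_u$
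and $\pr_u^0$. Let $\nu^0$ be the distribution proportional to $(\la^0_{uu'})_{u'}$. We
first show that
\begin{equation}\label{local}
 \Psi_u\le\frac{K_u}4+O(1/q)\bigl(A(\nu^0)+d\,B(\nu^0)\bigr).
\end{equation}
By Claim~\ref{vertex}, $\Psi_u\le C_1/q$ for an absolute constant $C_1$. So we may assume
that $K_u<4C_1/q$. Let $\nu$ be proportional to $(\la_{uu'})_{u'}$, and put
$\kappa=\KL(\nu\|\nu^0)$. Then
\[
 K_u=\la\kappa+\bigl(\la\ln(\la/\la^0)-\la+\la^0\bigr),
\]
and both terms are nonnegative. In view of \eqref{meandeg}, the smallness of the second
term forces $\la\ge d/2$. (In particular $\nu$ is well defined.) Hence
$\kappa\le2K_u/d\le1/q$.

Pinsker's inequality gives $\sum(\nu-\nu^0)^2\le2\kappa$, so that
\[
 A(\nu)\le2A(\nu^0)+4q^2\kappa .
\]
Let $\alpha$ and $\alpha^0$ be corresponding marginals of $\nu$ and $\nu^0$. We have
$\alpha^0_i\le2/q$ and $\sum_i\bigl(\sqrt{\alpha_i}-\sqrt{\alpha^0_i}\,\bigr)^2\le\kappa\le1/q$.
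Thus $\alpha_i\le6/q$, and $\sum_i(\alpha_i-\alpha^0_i)^2\le16\kappa/q$. It follows that
\[
 B(\nu)\le2B(\nu^0)+64\kappa .
\]
Substitute these bounds in Claim~\ref{corr} and average over $D$. The terms involving
$\kappa$ total $O(q\kappa)=O(K_u/\ell)$, which is at most $K_u/4$. This proves
\eqref{local}.

Now $\nu^0_{u'}=\rho_{u'}/Q_u$, and the two marginals of $\nu^0$ have entries
$(1/q-\rho_{a'b})/Q_u$ and $(1/q-\rho_{ab'})/Q_u$. A sum of squared deviations is least
when taken about the mean. Therefore $A(\nu^0)\le2\chi^2$, and
\[
 B(\nu^0)\le2q\sum_{a'}(\rho_{a'b}-q^{-2})^2+2q\sum_{b'}(\rho_{ab'}-q^{-2})^2 .
\]
When $u$ is drawn from $\rho$, each of $a$ and $b$ is uniform. So the average of
$B(\nu^0)$ is at most $4\chi^2/q^2$. As $d\le q^2$, averaging \eqref{local} proves the
claim.
\end{proof}

We turn to the unweighted function $f$. Let
\[
 \psi(x)=x\ln(qx)-x+\frac1q\ge0,\qquad\text{so that}\qquad
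 q\,\KL(\rho\|\rb)=\sum_{a,b}\psi(R_{ab}).
\]
We have $H(\rho)=2\ell-\KL(\rho\|\rb)$ and $Q=(1-1/q)^2(1+\chi^2/r^2)$. Using
$\ln(1+x)\le x$, we obtain
\begin{equation}\label{deficit}
 q\bigl(2s-f(\rho)\bigr)\ge\sum_{a,b}\varphi(R_{ab}),\qquad
 \varphi(x):=\psi(x)-\beta\Bigl(x-\frac1q\Bigr)^2,
\end{equation}
where $\beta=qd/(2r^2)=\ell+O(\ell/q)$. Since $\psi(1/q)=\psi'(1/q)=0$ and $\psi''(x)=1/x$
is decreasing, Taylor's formula with integral remainder shows that $(x-1/q)^2/\psi(x)$ is
increasing in $x$. Evaluating this ratio at $3/5$ and at $2/5$ gives
\begin{equation}\label{light}
 \beta\Bigl(x-\frac1q\Bigr)^2\le
 \begin{cases}\frac23\,\psi(x)&\text{for }0\le x\le3/5,\\[2pt]
 0.41\,\psi(x)&\text{for }0\le x\le2/5.\end{cases}
\end{equation}

\begin{claim}\label{central}
If $\rho$ is central then \eqref{Fc} holds.
\end{claim}

\begin{proof}
By \eqref{deficit} and \eqref{light}, we have $f(\rho)\le2s-\frac13\KL(\rho\|\rb)$ and
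$\chi^2\le q\KL(\rho\|\rb)/\ell$. So \eqref{F} and Claim~\ref{quad} give
\[
 F\le2s-\Bigl(\frac13-O(1/\ell)\Bigr)\KL(\rho\|\rb)-\frac14\sum_u\rho_uK_u .
\]
The last sum equals $d\,\KL(\pi\|\pi^\rho)$.
\end{proof}

\begin{claim}\label{intermediate}
If $\rho$ is intermediate then \eqref{Fi} holds.
\end{claim}

\begin{proof}
Let $J$ be the set of $a$ for which $R_{aa}$ is heavy. Put $j=|J|\ge1$ and
$T_J=\sum_{a\in J}t_a$. We bound the sum in \eqref{deficit} row by row.

Consider a row $R_a$ with $a\in J$, and write $t=t_a<2/5$. Then
\[
 H(R_a)\le t(1-\ln t)+t\ell,\qquad \sum_bR_{ab}^2\le(1-t)^2+t^2 .
\]
Consequently
\begin{align*}
 \sum_b\varphi(R_{ab})&=\ell-H(R_a)-\beta\Bigl(\sum_bR_{ab}^2-\frac1q\Bigr)\\
 &\ge t\bigl((1-2t)\ell+\ln t-1\bigr)-O(\ell/q)\\
 &\ge0.01\,\ell t-O(q^{-0.97}).
\end{align*}
For $t\ge0.01$ the last step holds because $1-2t\ge0.2$. For $t<0.01$ it holds because
$t(0.97\ell+\ln t-1)\ge-q^{-0.97}$.

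In the other rows every entry has $\varphi\ge0$, by \eqref{light}. Among them, the
$j(q-j)$ entries in columns belonging to $J$ are each at most $2/5$, and their sum is at
most $T_J$. The tangent to $\psi$ at $0.1/q$ gives $\psi(x)\ge0.9/q-x\ln10$. By
\eqref{light}, these entries contribute at least
\[
 0.59\Bigl(\frac{0.9\,j(q-j)}q-T_J\ln10\Bigr)\ge\frac{j(q-j)}{2q}-2T_J .
\]
Since $0.01\ell\ge3$, we conclude that
\[
 q\bigl(2s-f(\rho)\bigr)\ge\frac{j(q-j)}{2q}+T_J-O(jq^{-0.97}).
\]
If $j=1$, the right side is at least $1/2-o_q(1)$. If $2\le j\le q/2$, it is at least
$j(1/4-o_q(1))\ge1/2-o_q(1)$. If $j>q/2$, we use $q-j+T_J\ge T\ge q^{1/10}$ to see that it
is at least $T/4-O(q^{0.03})\ge1/2$. By \eqref{univ}, the remaining terms of $F$ total at
most $(1/4+o_q(1))/q$. This gives \eqref{Fi}.
\end{proof}

\begin{claim}\label{diagonal}
If $\rho$ is diagonal then \eqref{Fd} holds.
\end{claim}

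\begin{proof}
If $T=0$ then $f(\rho)=s$, and \eqref{univ} suffices. So assume $T>0$. We have
\[
 H(\rho)=\ell+\frac1q\sum_aH(R_a),\qquad
 Q=1-\frac1q-\frac1{q^2}\sum_a\Bigl(1-\sum_bR_{ab}^2\Bigr).
\]
Since $\ln(1-x)\le-x$ and $d/(2r)\ge\ell$,
\begin{equation}\label{fdiag}
 q\bigl(f(\rho)-s\bigr)\le\sum_aH(R_a)-\ell\sum_a\Bigl(1-\sum_bR_{ab}^2\Bigr).
\end{equation}
The diagonal entries contribute at most $T$ to $\sum_aH(R_a)$. The other entries, divided
by $T$, form a distribution with both marginals equal to $(t_a/T)$. Subadditivity of
entropy then gives
\[
 \sum_aH(R_a)\le T-T\ln T+2\sum_at_a\ln(T/t_a).
\]
No off-diagonal entry is heavy, so
\[
 1-\sum_bR_{ab}^2\ge2t_a-t_a^2-t_a\min(t_a,3/5)\ge2t_a\bigl(1-\min(t_a,4/5)\bigr).
\]
Writing $z_a=qt_a/T$, we obtain from \eqref{fdiag}
\begin{equation}\label{fdiag2}
 q\bigl(f(\rho)-s\bigr)\le T-T\ln T-2\sum_at_a\bigl(\ln z_a-\ell\min(t_a,4/5)\bigr).
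\end{equation}

For the weights, note that $2\ln\theta+2>0$. So \eqref{univ} and \eqref{off} together show
that, for $u=(a,b)$ with $a\ne b$ and an absolute constant $C_2$,
\[
 \Psi_u-\frac{K_u}2\le2\ln\theta+O(1/q)+\min(2,C_2\ell t_a)+\min(2,C_2\ell t_b).
\]
We use this for the off-diagonal classes, and \eqref{univ} for the diagonal ones. Adding
\eqref{fdiag2} gives
\begin{multline}\label{total}
 q(F-s)\le(1-\theta)^2+T\Bigl(1-\ln\frac T{\theta^2}\Bigr)+O\Bigl(\frac{\ell+T}q\Bigr)\\
 -2\sum_at_a\bigl(\ln z_a-\eta(t_a)\bigr),
\end{multline}
where $\eta(t)=\ell\min(t,4/5)+\min(2,C_2\ell t)$.

We next bound the last sum from below. Because $\sum_at_a=T$,
\[
 \sum_at_a\ln z_a=\sum_ay_a,\qquad
 y_a:=\frac Tq\,(z_a\ln z_a-z_a+1)\ge\max\bigl(0,\;t_a(\ln z_a-1)\bigr).
\]
There are three kinds of index $a$.
\begin{itemize}
\item If $t_a\ge q^{-1/20}$, then $\ln z_a\ge0.85\ell$ while $\eta(t_a)\le0.8\ell+2$. So
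$y_a\ge t_a\eta(t_a)$.
\item If $t_a<q^{-1/20}$ and $z_a>e^2$, then $\eta(t_a)\le1$. So again
$y_a\ge t_a\ge t_a\eta(t_a)$.
\item Otherwise $t_a\le e^2T/q$, so that $\eta(t_a)=O(\ell T/q)$. These indices contribute
$O(\ell T^2/q)$ to $\sum_at_a\eta(t_a)$.
\end{itemize}
Thus \eqref{total} becomes
\[
 q(F-s)\le(1-\theta)^2+T\Bigl(1-\ln\frac T{\theta^2}\Bigr)
 +O\Bigl(\frac{\ell+T+\ell T^2}q\Bigr).
\]
The middle term is at most $\theta^2$, its value at $T=\theta^2$. This proves the claim
for $T\le3$. For $3<T<q^{1/10}$ the middle term is less than $-0.09\,T$, and the error
term is $o_q(1)\,T$.
\end{proof}

Lemma~\ref{Flemma} is now proved, and with it Theorem~\ref{main}.

\section{The number of colorings in the condensed phase}\label{counting}

For $\theta>1/2$ the weights favor colorings with about $\theta n/q$ free vertices, and
such a coloring lies in a cluster of about $2^{\theta n/q}$ others. The diagonal part of
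the second moment is then dominated by colorings with too many free vertices. We discard
these.

\begin{proof}[Proof of Theorem~\ref{count}]
By Lemma~\ref{transfer}, it suffices to prove the upper bound almost surely for $M$ at a
slightly smaller rational degree, and the lower bound with probability $\Omega_*(1)$ for
$M$ at a slightly larger one. We change $d$ by less than $1/q$, so that \eqref{s} remains
valid with the given $\gamma$.

\smallskip\noindent\textbf{Upper bound.}
Take $\theta=\theta_\gamma$. If $M$ is colorable, Remark~\ref{coding} gives
$Z_q^{\log_2(2\theta)}\le\Pi_\theta\Xall_\theta$. By \eqref{Pi}, Lemma~\ref{first} and
Markov's inequality, almost surely
\[
 \log_2(2\theta)\cdot\frac1n\ln Z_q\le\frac{\gamma/2-1+\theta}q+O(\ell/q^2)
 =\frac{\theta\ln(2\theta)}q+O(\ell/q^2).
\]
Now divide by $\log_2(2\theta)$, which is positive and depends only on $\gamma$.

\smallskip\noindent\textbf{Lower bound.}
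Define $\theta$ by $\Lambda(\theta)=\gamma/2-C_3\ell/q$, where $C_3$ is a large absolute
constant. Since $\Lambda'(\theta_\gamma)>0$, the difference $\theta_\gamma-\theta$ is at
most $\ell/q$ times a constant depending on $\gamma$. Put $\zeta=\sqrt{\theta/2}$, which
lies in $[1/2,1]$. Call a balanced coloring $\sigma$ of $M$ \emph{good} if
\begin{gather}
 \Bigl|\frac{\Phi(\sigma)}n-\frac\theta q\Bigr|\le\frac{C_4\ell}{q^2},\qquad
 \Bigl|\frac{\ln\Pi_x}n+\frac{1-x}q\Bigr|\le\frac{C_4\ell}{q^2}
 \quad\text{for }x\in\{\theta,\zeta\},\label{good1}\\
 \frac1n\ln Z_q(M)\ge\frac{\theta\ln2}q-\frac{C_4\ell}{q^2}.\label{good2}
\end{gather}
Here $C_4$ is a large absolute constant that does not depend on $C_3$. Let $Y$ be the sum
of $W_\theta(\sigma)$ over the good colorings. It is enough to show that
$\pr(Y>0)=\Omega_*(1)$.

\emph{We first bound $\ex[Y]$.} Fix a balanced $\sigma$ and an array $N$ satisfying
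\eqref{typN}. Condition $M$ on $N$, and reweight its law by $W_\theta(\sigma)$. As in the
proof of Lemma~\ref{first}, the profiles are then independent samples from the laws
$\pr_u^w$ with $\la_{uu'}=d/r$, conditioned on an event of probability $n^{-O_*(1)}$. The
pairing of half-edges is still uniform. By Hoeffding's inequality, a sum of bounded
functions of the profiles is almost surely within $n^{2/3}$ of its unconditioned mean.

Under $\pr_u^w$ the degree is Poisson with mean $d$, and the vertex is free with
probability $\ex[\theta p_D/\omega_D]=\theta/q+O(\ell/q^2)$. So \eqref{good1} holds almost
surely, by Lemma~\ref{weights}(b).

For distinct colors $a,a',c$, let $x_{aa'c}$ be the number of half-edges of type $(a,a')$
at free vertices where $c$ is absent. Since $w\le2$, its unconditioned mean is at most
$2(n/q)(d/r)e^{-d/r}$. Hence almost surely all $x_{aa'c}$ are $O(n\ell/q^3)$. Call an edge
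\emph{bad} if both its ends are free and some color is absent at both. Given the profiles,
the expected number of bad edges is at most
\[
 \sum_{a,a',c}\frac{x_{aa'c}\,x_{a'ac}}{N_{aa'}}
 =q^3\cdot\frac{O(n^2\ell^2/q^6)}{\Omega(n\ell/q)}=O(n\ell/q^2).
\]
So with probability at least $1/2-o(1)$ there are $O(n\ell/q^2)$ bad edges. For each free
vertex that is on no bad edge, select one absent color. Switching any subset of these
vertices to their selected colors gives a coloring, and \eqref{good2} follows.

Thus $\sigma$ is good with probability at least $1/3$ under the reweighted law, for large
$n$. Using \eqref{condW} as in Lemma~\ref{first}, we get
$\ex[Y]=\Omega_*(n^{-r/2}e^{ns})$.

\emph{We now bound $\ex[Y^2]$.} By Corollary~\ref{sum}, central and intermediate overlaps
contribute $O_*(n^{-r}e^{2ns})$. For diagonal overlaps we change weights. By \eqref{W} and
\eqref{good1}, every good coloring satisfies
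\[
 W_\theta(\sigma)\le W_\zeta(\sigma)\,
 \exp\Bigl[n\Bigl(\frac{\theta\ln(\theta/\zeta)+\zeta-\theta}q+O(\ell/q^2)\Bigr)\Bigr].
\]
Apply this to both colorings of a pair, and then use Corollary~\ref{sum} with $\zeta$ in
place of $\theta$. Since $2\zeta^2=\theta$,
\[
 (1-\zeta)^2+\zeta^2+2\theta\ln(\theta/\zeta)+2\zeta-2\theta
 =1-\theta+\theta\ln(2\theta)=\Lambda(\theta).
\]
So the diagonal overlaps contribute at most
\[
 n^{O_*(1)}\exp\Bigl[n\Bigl(s+\frac{\Lambda(\theta)}q+O(\ell/q^2)\Bigr)\Bigr].
\]
By \eqref{s} and the choice of $\theta$, this is $e^{2ns-\Omega_*(n)}$ once $C_3$ is large
enough. Hence $\ex[Y^2]=O_*(\ex[Y]^2)$, and the Cauchy--Schwarz inequality gives
$\pr(Y>0)=\Omega_*(1)$.
\end{proof}

\end{document}
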